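\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tn}[1]{\|#1\|_{\mathbb{T}}}
\newcommand{\Decode}{\textsc{Decode}}
\newcommand{\Lookup}{\textsc{Lookup}}
\newcommand{\HashToBins}{\textsc{HashToBins}}
\newcommand{\OneStage}{\textsc{OneStage}}
\newcommand{\RecoveryStage}{\textsc{RecoveryStage}}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\loc}{loc}
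\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\score}{score}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Deterministic Super-resolution and Sparse Continuous Fourier Transform in Any Dimension: Almost Linear Time and Sample Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Super-resolution asks for the positions and amplitudes of $k$ point sources, given noisy Fourier measurements from a bounded window. The fast algorithms known for this problem choose their measurements at random, so they promise nothing once the sources or the noise depend on that choice. Jin, Liu and Song asked whether a deterministic algorithm exists, even in one dimension.

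We give one for every dimension $d$. For any fixed $\alpha>0$, its sample complexity and running time are $k^{1+\alpha}$ times a polynomial in $d$ and the logarithm of the bandwidth. The window exceeds the inverse separation of the sources by a factor that is polynomial in $d$ and polylogarithmic in the other parameters. The same sample points work for all signals and all noise. The main tool is an explicit family of real linear maps with small entries that hashes every separated set of off-grid frequencies with few collisions.
\end{abstract}

\tableofcontents

\section{Introduction}

An imaging system sees only a bounded part of the Fourier transform of a scene. When the scene consists of a few point sources, their positions can still be found far more precisely than this limit suggests. This is super-resolution. A physical instrument usually fixes its pattern of measurements once and uses it for every scene, so one would like a single pattern that is guaranteed to work, together with a fast way to decode it.

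We follow the language of \cite{jls23}, in which sources are frequencies and measurement locations are times. A \emph{tone} is a function $v e^{2\pi\mathbf{i} f^\top t}$ with $v\in\C$ and $f\in[-F,F]^d$. We may sample
\[
x(t)=x^*(t)+h(t)+g(t),\qquad t\in[-T,T]^d ,
\]
at points of our choice. The signal $x^*=\sum_i x_i$ is a sum of at most $k$ tones, with amplitudes $v_i$ and frequencies $f_i$ at pairwise $\ell_\infty$-distance at least $\eta$. (A Euclidean gap $\eta$ gives an $\ell_\infty$ gap $\eta/\sqrt d$, which changes none of our bounds.) The background $h(t)=\int e^{2\pi\mathbf{i} f^\top t}\,\mathrm{d}\wh h(f)$ comes from an arbitrary complex measure on $[-F,F]^d$, with total variation $\|\wh h\|$. The noise $g$ is an arbitrary function.

A deterministic algorithm has no control over how the values of $g$ at its samples compare with the values elsewhere. So the noise level must be measured on the samples. Our sample set comes with a probability distribution $\mu$, and we put
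\[
\N^2:=\E_{t\sim\mu}|g(t)|^2 .
\]
In particular $\N\le\max|g|$. We measure errors in the norm $\|y\|_\infty:=\sup_{t\in[-T,T]^d}|y(t)|$.

Table~\ref{tab} summarizes earlier algorithms. Those that are nearly linear in $k$ are randomized. The stable deterministic ones either read a full grid of samples, or need integer frequencies and take quadratic time.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
{\bf Refs} & {\bf Samples and time} & {\bf Frequencies} & {\bf Deterministic}\\ \hline
\cite{cf14,m15} & $\poly((FT)^d)$ & real, low dimension & yes\\ \hline
\cite{i13} & $k^2\poly(d,\log F)$ & integer & yes\\ \hline
\cite{hk15} & $\poly(k,d)$ & real & no\\ \hline
\cite{ps15} & $\widetilde O(k)$ & real, $d=1$ & no\\ \hline
\cite{jls23} & $\widetilde O(k)\cdot2^{O(d\log d)}\log^{O(d)}k$ & real & no\\ \hline
\cite{kklz26} & $\widetilde O(kd)$ & real & no\\ \hline
Ours & $k^{1+\alpha}\poly(d,\log(FT))$ & real & yes\\ \hline
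\end{tabular}
\caption{A coarse comparison. The rows differ in their noise models, guarantees and durations.}
\label{tab}
\end{table}

Jin, Liu and Song \cite{jls23} left open whether the continuous problem has a deterministic sparse Fourier algorithm, already for $d=1$. They also singled out the exponential dependence on $d$ as a limit of their sampling method. Together these give the question of this paper:
\begin{center}
\emph{Can super-resolution be deterministic, almost linear in the number of sources,\\ and polynomial in the dimension, all at once?}
\end{center}
We show that it can.

\subsection{Our results}

Our algorithm is called \RecoveryStage. In the informal statements, $\alpha>0$ is any fixed constant and $\delta=1/\poly(k)$.

\begin{theorem}[Informal tone estimation, see Theorem~\ref{thm:main}]\label{thm:i1}
Let $T\ge\eta^{-1}\poly(d,\log k,\log(F/\eta))$. Then \RecoveryStage{} constructs its sample points, reads them and decodes, deterministically and in total time $k^{1+\alpha}\poly(d,\log(FT))$. The points depend only on the parameters. For every $x^*$, $h$ and $g$, it outputs $k$ tones $x_i'$ that can be ordered so that
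\[
\sum_i\|x_i-x_i'\|_\infty\ \lesssim\ d\log(FT)\cdot\big(\sqrt k\,\N+\|\wh h\|\big)+\delta\|v\|_1 .
\]
\end{theorem}

So, apart from the factor $d\log(FT)$, the noise causes an average error of $\N/\sqrt k$ per tone. We also get a guarantee for the whole signal, and a sum-of-squares guarantee like that of \cite{ps15,jls23} for almost all tones.

\begin{theorem}[Informal signal reconstruction, see Theorem~\ref{thm:main}]
The bound of Theorem~\ref{thm:i1} also holds for $\|\sum_i x_i'-x^*\|_\infty$. If $h=0$, then outside a set of $k^{1-\Omega(\alpha)}$ indices,
\[
\sum_i\|x_i-x_i'\|_\infty^2\ \lesssim\ d^2\log^2(FT)\log k\cdot\N^2+\delta^2\|v\|_2^2 .
\]
\end{theorem}

\begin{remark}
An error $\rho=\|x_i-x_i'\|_\infty$ gives $|v_i-v_i'|\le\rho$. If $|v_i|>\rho$, it also gives $\|f_i-f_i'\|_1\le\rho/(2T|v_i|)$.

The factor $\sqrt k$ in Theorem~\ref{thm:i1} is necessary for every sample set. Take $k$ separated tones with amplitudes $\pm a/\sqrt k$. For some choice of signs, the noise $g=-x^*$ has level $\N\le a$. The data then vanish, so an algorithm that is exact on the zero signal has total error $\sqrt k\,a$.
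\end{remark}

\noindent{\bf Preliminary discussion.} To our knowledge, no stable deterministic algorithm with subquadratic cost was known for this problem, even for $d=1$. Our result falls short of the randomized ones in three ways. The cost is $k^{1+\alpha}$ and not $k\poly(\log k)$. The polynomial in the duration has a degree that grows with $1/\alpha$. And the sum-of-squares bound excludes a vanishing fraction of the tones.

\subsection{Related works}

\subsubsection{Super-resolution with other goals}
Cand\`es and Fernandez-Granda \cite{cf14}, Moitra \cite{m15}, and Chen and Moitra \cite{cm21} study how small the separation can be, and allow a cost polynomial in the bandwidth. Huang and Kakade \cite{hk15} use random samples to get a cost polynomial in $k$ and $d$. Chen, Kane, Price and Song \cite{ckps16} remove the separation assumption in one dimension, again with random samples.

\subsubsection{Earlier sparse Fourier transforms}
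{\bf The discrete model.} Randomized algorithms take time nearly linear in $k$ \cite{hikp12}. Deterministic algorithms for integer frequencies take time about $k^2$ \cite{i13,mzic19,ln20}. For that price they give $\ell_2/\ell_1$ or $\ell_\infty/\ell_1$ guarantees, which are stronger than our $\ell_1$-type guarantee. On power-of-two grids of any dimension, there is a deterministic almost quadratic algorithm for exactly sparse signals \cite{bkm23} and a robust randomized polynomial-time algorithm \cite{cl26}.

The work closest to ours in spirit is that of Cheraghchi and Indyk \cite{ci17}. They obtain a deterministic $k^{1+\alpha}$-time Walsh--Hadamard transform with an $\ell_1/\ell_1$ guarantee, using linear lossless condensers over $\mathbb{F}_2$. As noted in \cite{ln20}, this connection does not carry over to cyclic groups.

\medskip\noindent{\bf The continuous model.} Price and Song \cite{ps15} treat $d=1$, and \cite{jls23} treats every constant $d$. Kalavasis, Kothari, Li and Zampetakis \cite{kklz26} avoid the exponential dependence on $d$ by projecting onto random lines. They recover the tones whose amplitudes exceed the noise level. All three algorithms are randomized.

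\subsection{Our techniques}

We keep the hash, filter and locate framework of \cite{hikp12,ps15,jls23}. The hashing and the decoding both have to change.

\subsubsection{Hashing and sampling}
{\bf The obstacles.} Sampling at the points $a+A^\top t$, with $t\in\Z^m$, sends a frequency $f$ to $Af \bmod 1$. At resolution $1/D$ there are $D^m\approx k$ bins, and a sharp filter costs a polylogarithmic factor for each row of $A$. If $D$ is a large power of the logarithm, this overhead is only $k^\alpha$, whatever $d$ is. The difficulty is to write down a short list of matrices that works for every set of frequencies.

Pairwise collision bounds alone need about $k$ matrices, which gives a quadratic cost. Algebraic condensers over finite fields are not directly usable, because a matrix magnifies the distance from $f$ to any grid. The entries of $A$ must be small, since they determine the duration. Finally, a difference of frequencies that becomes a point of small order on the torus can afterwards reach only a few bins.

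\medskip\noindent{\bf Our approach.} We use the designs of Nisan and Wigderson \cite{nw94}, as in Trevisan's extractor \cite{t01,rrv02}. They need no algebra, so they tolerate rounding. There are three steps.
\begin{itemize}
\item We start with $O(d\log(FT))$ linear forms that tell all separated frequencies apart. We repeatedly replace $n$ forms by $\sqrt n$ forms that still isolate almost every frequency. The idea of keeping the tables of a reconstruction argument is due to Ta-Shma, Umans and Zuckerman \cite{tuz07}. We apply this step to $D$ dilates of the frequency set at once, which rules out points of small order.
\item From the few remaining forms, a second design gives matrices with typical bin load $k^{O(\alpha)}D^{O(1)}$. This step is affordable only because the first step has removed the dependence on $d$ and $F$.
\item A small pairwise hash, built by derandomized squaring \cite{rv05}, resolves the remaining collisions.
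\end{itemize}

\subsubsection{Sparse recovery}
{\bf The obstacles.} With a fixed short list of matrices, some tones may never be isolated. So we must subtract estimates and iterate, as in \cite{bir08,ci17}. Off the grid, subtraction leaves two nearly cancelling frequencies for each tone, and the residual is no longer separated.

\medskip\noindent{\bf Our approach.} We treat each such pair as one object, whose size is its supremum on the window. To estimate a tone again, we add its old estimate back, so that its bin holds a pure tone. Our filter is a probability distribution. Hence it satisfies Bessel's inequality with a constant independent of $m$, and it never amplifies a tone. The second property lets us rank competing estimates by their amplitudes. Each round then halves the total error, up to the noise.

\section*{Roadmap}
Section~\ref{sec:pre} fixes notation and parameters. Section~\ref{sec:tools} collects pseudorandomness tools, and Section~\ref{sec:hash} uses them to build the hash family. Section~\ref{sec:bins} defines the sample set and bounds the errors in the bins. Section~\ref{sec:loc} decodes a single tone. Section~\ref{sec:rec} gives the recovery algorithm and proves the main theorem. Section~\ref{sec:con} lists open problems.

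\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Let $e(s):=e^{2\pi\mathbf{i}s}$. For a real vector, $|u|$ is the $\ell_\infty$-norm, and all distances between frequencies use this norm. We write $\tn{\theta}$ for the $\ell_\infty$-distance from $\theta$ to the integer lattice. A tone $\tau$ has amplitude $v_\tau$ and frequency $f_\tau$, and the zero function counts as a tone.

Lists may have repetitions, and a random element of a list is uniform. The logarithm $\log$ has base two, and entropy $\Ent$ is in nats. The symbols $O(\cdot)$ and $\lesssim$ hide absolute constants. Real arithmetic, comparison, rounding, $e(\cdot)$ and $\arg$ have unit cost.

\subsection{Parameters}
\begin{definition}[Setup]\label{def:setup}
Let $k\ge2$, $d\ge1$, $0<\eta\le F$, $T\ge1/\eta$ and $\alpha,\delta\in(0,1/2)$. Let $C_0,C_1,C_2$ be sufficiently large absolute constants, chosen in this order.
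\begin{itemize}
\item $J:=\lceil\log(4FT)\rceil$ and $L:=1+2d(J+1)$.
\item $r$ is the least even integer with $2^r\ge C_0kL/\delta$.
\item $\eps:=1/(C_0Lk^\alpha\log k)$.
\item $D$ is the least power of two with $D\ge r^{C_1/\alpha}$.
\item $\sigma:=\eta/(8(d+1))$ and $\eta_0:=\sigma/(4(d+1))$.
\end{itemize}
Throughout, we assume the \emph{duration requirement} $T\eta\ge L^{C_2}r^{C_2/\alpha}$.
\end{definition}

In particular $D/\eta_0\le T$ and $T\sigma\ge2$. The constants hidden in our error bounds do not depend on $C_0,C_1,C_2$.

We find nearby frequencies with shifted grids, as in \cite{c98}.

\begin{fact}[Shifted grids]\label{fact:grid}
Consider the $d+1$ grids of half-open cubes of side $s$, shifted by $\frac{js}{d+1}(1,\dots,1)$ for $j=0,\dots,d$. Two points that share a cell are at distance less than $s$. Two points at distance less than $s/(d+1)$ share a cell in some grid.
\end{fact}
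\begin{proof}
The first claim is clear. For the second, each of the $d$ coordinates separates the two points in at most one grid.
\end{proof}

\section{Pseudorandomness tools}\label{sec:tools}

A \emph{frame} is a finite list $B$ of real vectors. It \emph{detects} $\Delta$ if $\tn{b^\top\Delta}\ge1/4$ for some $b\in B$. Its \emph{length} is $\max_{b\in B}|b|$. Each list below can be computed in time polynomial in the dimension and in the stated bound on its size.

We use one external result. For every $q$, the Gabber--Galil graph is an explicit $8$-regular graph on $\Z_q^2$ whose nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$ \cite[Theorem 8.2]{hlw06}. Take even powers of it. For each $\lambda\le1/2$ and $a\ge1$, this gives a graph on $4^a$ vertices with nontrivial eigenvalues at most $\lambda$ in absolute value, whose degree is a power of four and at most $\lambda^{-O(1)}$.

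\begin{lemma}[Small bias]\label{lem:bias}
Let $B$ have $n\ge2$ vectors and let $0<\beta\le1/2$. There is a list $U$, whose size is a power of two and at most $(n/\beta)^{O(1)}$, such that $|\E_{u\in U}e(u^\top\Delta)|\le\beta$ for every $\Delta$ detected by $B$. Each $u$ is a sum of at most $n^{O(1)}\log(1/\beta)$ vectors of $B$.
\end{lemma}
\begin{proof}
Call $|\E e(u^\top\Delta)|$ the bias. Pad $B$ with zeros to a size $4^a\in[2n,8n)$. One term of the average is $1$ and another has nonpositive real part, so the bias is at most $1-1/(14n)$.

Now replace the list by the sums $u+u'$ over the directed edges of an expander on it. Split the function $u\mapsto e(u^\top\Delta)$ into its mean and its mean-zero part. This shows that a bias $b$ becomes at most $b^2+\lambda(1-b^2)$.

Use $\lambda=1/10$ while the bound $b$ exceeds $1/5$. Each step multiplies $1-b$ by at least $1.08$, so $O(\log n)$ steps suffice. Then start from $b=1/5$ and use $\lambda=b^2$, which replaces $b$ by $2b^2$. After $\log\log(1/\beta)+O(1)$ such steps the bias is at most $\beta$, and the degrees of these steps multiply to $\beta^{-O(1)}$. Every step doubles the number of summands.
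\end{proof}

We say that $B$ \emph{fully detects} $\Delta$ if it detects $j\Delta$ for every $j=1,\dots,D$.

\begin{lemma}[Pairwise hashing]\label{lem:pair}
Let $B\subset\R^d$ have $n\ge2$ vectors and let $m\ge1$. There is a list of $m\times d$ matrices $A$, whose size is a power of two and at most $(nD^m)^{O(1)}$, such that
\[
\Pr\big[\tn{A\Delta}\le4/D\big]\le(40/D)^m
\]
for every $\Delta$ fully detected by $B$. The entries are at most $(nmD)^{O(1)}$ times the length of $B$.
\end{lemma}
\begin{proof}
Consider the frame of all $m\times d$ matrices that have one row in $B$ and all other rows zero. It detects $\mathbf{j}\Delta^\top$ for every nonzero $\mathbf{j}\in\Z^m$ with $|\mathbf{j}|\le D$. Apply Lemma~\ref{lem:bias} to it with $\beta=(8/D)^m$.

Let $\kappa(\theta):=|\frac8D\sum_{0\le j<D/8}e(j\theta)|^2$. We have $\kappa(\theta)\ge4/\pi^2\ge2/5$ when $\tn\theta\le4/D$. The Fourier coefficients of $\kappa$ are nonnegative and sum to one, and the constant term is $8/D$. Hence the probability is at most
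\[
(5/2)^m\,\E\prod_i\kappa((A\Delta)_i)\le(5/2)^m\big((8/D)^m+\beta\big)\le(40/D)^m. \qedhere
\]
\end{proof}

The next lemma is the weak design of \cite{rrv02}, together with the standard reconstruction step stated in terms of entropy.

\begin{lemma}[Designs]\label{lem:design}
Let $\ell,q,m\ge1$ and let $y\in\{0,1\}^{\ell\times q}$ be uniform. There are substrings $y^{(1)},\dots,y^{(m)}\in\{0,1\}^\ell$ of $y$ with the following properties. Write $y_{-i}$ for the bits outside $y^{(i)}$.
\begin{description}
\item[Property I:] Once $y_{-i}$ is fixed, all of $y^{(1)},\dots,y^{(i-1)}$ lie in a set $I=I(i,y_{-i})$ of size at most $(i-1)e^{\ell/q}$.
\item[Property II:] Let $X$ be independent of $y$, and let $(c_p)_{p\in\{0,1\}^\ell}$ be functions with finite ranges. Put $Z_i:=c_{y^{(i)}}(X)$ and $W:=(c_p(X))_{p\in I}$. Then
\[
\Ent(Z_i\mid Z_1,\dots,Z_{i-1},y)\ \ge\ \Ent(Z_i\mid W,y).
\]
\end{description}
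The substrings can be found in time $q^\ell\poly(m,\ell)$.
\end{lemma}
\begin{proof}
Each substring takes one position from each of the $\ell$ rows. For a random choice of the $i$-th substring, the mean of $\sum_{j<i}2^{\#\text{positions shared with }y^{(j)}}$ is $(i-1)(1+1/q)^\ell$. Exhaustive search finds a choice that does no worse, and this sum bounds $|I|$. Property II holds because $Z_1,\dots,Z_{i-1}$ are functions of $(W,y)$.
\end{proof}

We will use this lemma with $X$ uniform on a finite set $S$. Given $i$ and $y_{-i}$, the value of $W$ partitions $S$ into \emph{classes}. Let $X'$ be a uniform element of the class of $X$, and let $\pi_i:=\Pr[c_{y^{(i)}}(X)=c_{y^{(i)}}(X')]$. Note that $y^{(i)}$ is uniform and independent of $(X,X',y_{-i})$. Entropy is at least the negative logarithm of the collision probability, so Jensen's inequality gives
\begin{equation}\label{eq:coll}
\Ent(Z_i\mid Z_1,\dots,Z_{i-1},y)\ \ge\ -\ln\pi_i\ \ge\ 1-\pi_i .
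\end{equation}

\section{Hashing in multiple dimensions}\label{sec:hash}

This section proves the following theorem.

\begin{theorem}[Hash family]\label{thm:hash}
There is a list $\cH$ of real $m\times d$ matrices, with entries at most $(LD)^{O(1)}/\eta$, such that
\[
m=O(r),\qquad D^m\le k^{1+O(\alpha)}(LD)^{O(1)},\qquad |\cH|\le k^{O(\alpha)}L^{O(1)}2^{O(\alpha^{-3}\log^2r)} .
\]
The time needed to construct it obeys the same bound as $|\cH|$. For a random $A\in\cH$:
\begin{description}
\item[Property I:] If $\eta_0\le|\Delta|\le2F$, then $\Pr[\tn{A\Delta}\le4/D]\le0.01$.
\item[Property II:] Let $S\subset[-F,F]^d$ be $\eta_0$-separated, with $|S|\le k$. There are subsets $S_A\subseteq S$ with $\E|S_A|\ge0.97|S|$, such that $\tn{A(\xi-\xi')}>4/D$ for distinct $\xi,\xi'\in S_A$. Moreover, for every finite positive measure $\nu$ on $[-F,F]^d$,
\[
\E\sum_{\xi\in S_A}\nu\big\{f:\ |f-\xi|\ge\eta_0,\ \tn{A(f-\xi)}\le2/D\big\}\ \le\ \eps\|\nu\| .
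\]
\end{description}
\end{theorem}

\subsection{Shrinking a frame}
A point $\xi$ of a set $S$ is \emph{lonely for $B$} if $B$ detects $\xi-f$ for every other $f\in S$.

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $B$ have $n$ vectors, where $n$ exceeds an absolute constant. There is a list of $n^{O(1)}$ frames $B'$, each with $\lfloor\sqrt n\rfloor$ vectors and with length at most $n^{O(1)}$ times that of $B$, such that the following holds. For every set $S\subset\R^d$ with $1\le|S|\le k$, a uniform $X\in S$ and a random $B'$,
\[
\Pr[X\text{ is lonely for $B$ but not for }B']\ \le\ 7n^{-1/8}\ln k .
\]
\end{lemma}
\begin{proof}
Take a list $(u_p)_{p\in\{0,1\}^\ell}$ of bias $1/10$ from Lemma~\ref{lem:bias}, so that $\ell=O(\log n)$. Apply Lemma~\ref{lem:design} with $m=\lceil n^{1/8}\rceil$ and a constant $q$ for which $e^{\ell/q}\le n^{1/8}$. Then $|I|\le n^{1/4}$. For each pair $(i,y)$ define
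\[
B':=\{2^ju_p:\ p\in I(i,y_{-i}),\ 0\le j\le\log n\},
\]
padded with zeros. This frame detects $\Delta$ whenever $\tn{u_p^\top\Delta}\ge1/n$ for some $p\in I$.

For the analysis only, draw $\omega\in[0,1)$ uniformly and put $c_p(f):=\lfloor8(u_p^\top f+\omega)\rfloor\bmod8$. First fix $\omega$. Suppose $B$ detects $f-f'$. If $c_p(f)=c_p(f')$, then $1+\cos(2\pi u_p^\top(f-f'))\ge1.7$. By Markov's inequality, this happens for less than $2/3$ of the indices $p$.

Let $\gamma_i$ be the probability that $X$ is lonely for $B$ and is not alone in its class. In that event $X'\ne X$ with probability at least $1/2$. So $1-\pi_i\ge\gamma_i/6$. The left sides of \eqref{eq:coll} sum to at most $\Ent(X)\le\ln k$. Therefore $\E_i\gamma_i\le6\ln k/m$.

Now suppose that $X$ is alone in its class but is not lonely for $B'$. Then some $f\ne X$ has $\tn{u_p^\top(X-f)}<1/n$ for all $p\in I$, and $c_p(f)\ne c_p(X)$ for some $p\in I$. For that $p$, the number $u_p^\top X+\omega$ is within $1/n$ of a multiple of $1/8$. Over the choice of $\omega$, this has probability at most $16|I|/n\le n^{-1/8}\ln k$. Adding the two bounds proves the lemma.
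\end{proof}

\subsection{Spreading over the bins}
\begin{lemma}[Spreading]\label{lem:spread}
Let $B$ have $D^{O(1)}$ vectors, and let $m_1:=\lceil\ln k/\ln D\rceil$. There is a list of $2^{O(\alpha^{-1}\log^2D)}$ matrices $A_1\in\R^{m_1\times d}$, with entries at most $D^{O(1)}$ times the length of $B$, such that the following holds. Let $1\le|S|\le k$, and suppose $B$ fully detects all nonzero differences in $S$. Put
\[
\load(\xi):=\#\{f\in S:\ \tn{A_1(\xi-f)}\le4/D\},\qquad\Lambda:=(k^{3\alpha}D^2)^{100}.
\]
Then $\Pr[\load(X)>\Lambda]\le0.01$ for a uniform $X\in S$ and a random $A_1$.
\end{lemma}
\begin{proof}
Take the row vectors $(u_p^\top)_{p\in\{0,1\}^\ell}$ of Lemma~\ref{lem:pair} with $m=1$, so that $\ell=O(\log D)$. Apply Lemma~\ref{lem:design} with $q=\lceil\ell/\alpha\rceil$. For each of the $2^{q\ell}$ seeds $y$, let $A_1$ have the rows $u_{y^{(i)}}^\top$ for $i\le m_1$. Put $c_p(f):=\lfloor Du_p^\top f\rfloor\bmod D$ and $s:=|S|$.

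There are at most $D^{e^\alpha(i-1)}$ classes, and $\Pr[X'=X]$ is the expected number of classes divided by $s$. Hence
\[
\pi_i\le40/D+D^{e^\alpha(i-1)}/s .
\]
Suppose $s\ge D$, and let $i_0:=e^{-\alpha}\ln(s/D)/\ln D$. Then $i_0+1\le m_1$, and $\pi_i\le41/D$ for all $i\le i_0+1$. Write $Z=(Z_i)_{i\le m_1}$. By \eqref{eq:coll} and $D^\alpha\ge41$,
\[
\Ent(Z\mid y)\ \ge\ i_0\ln(D/41)\ \ge\ (1-2\alpha)\ln(s/D).
\]
Therefore $\Ent(X\mid Z,y)\le2\alpha\ln k+\ln D$. This bound is trivial when $s<D$.

Let $N(z)$ be the number of points of $S$ with $Z=z$. Then $\Ent(X\mid Z,y)=\E\ln N(Z)$. Every point counted by $\load(X)$ lies in one of the $9^{m_1}$ cells within cyclic distance four of $Z$. This relation between cells is symmetric, so $\E[\load(X)/N(Z)]\le9^{m_1}$. Jensen's inequality now gives
\[
\E\ln\load(X)\le2\alpha\ln k+\ln D+m_1\ln9\le3\alpha\ln k+2\ln D .
\]
Markov's inequality finishes the proof.
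\end{proof}

\subsection{Performance guarantees}
\begin{proof}[Proof of Theorem~\ref{thm:hash}]
{\bf Construction.} Let $\mathbf{e}_1,\dots,\mathbf{e}_d$ be the standard basis. Let $B_0$ consist of the vectors $2^j\mathbf{e}_i/(8DF)$ for $0\le j\le\lceil\log(2DF/\eta_0)\rceil$. It has $n_0=O(L)$ vectors and length at most $1/\eta_0$. It detects every $\Delta$ with $\eta_0\le|\Delta|\le2DF$, since one of the numbers $2^j|\Delta|/(8DF)$ lies in $[1/4,1/2]$. So it fully detects every $\Delta$ with $\eta_0\le|\Delta|\le2F$.

Starting from $B_0$, apply Lemma~\ref{lem:shrink} with independent choices until the frame has at most $n_*:=(1400D\ln k)^8=D^{O(1)}$ vectors. Call the result $B$. The sizes $n_t$ of the successive frames satisfy $\prod_tn_t\le n_0^2$. So there are $L^{O(1)}$ choices for $B$, and its length is at most $L^{O(1)}/\eta_0$.

Draw $A_1$ from Lemma~\ref{lem:spread} applied to $B$. Independently, draw $A_2$ from Lemma~\ref{lem:pair} applied to $B_0$, using the least number $m_2$ of rows with $(40/D)^{m_2}\le\eps/\Lambda$. Let $A$ consist of the rows of $A_1$ and $A_2$, and let $\cH$ list all outcomes.

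We have $D^{m_1}\le kD$ and $D^{m_2}\le D(\Lambda/\eps)^2$. Since $\log D=O(\alpha^{-1}\log r)$, the bounds on $m$, $D^m$, $|\cH|$, the entries and the time follow. Property I follows from the choice of $A_2$.

\medskip\noindent{\bf Property II.} Fix $j\le D$. Every point of the dilate $jS$ is lonely for $B_0$. A uniform point of $jS$ fails to be lonely for $B$ with probability at most
\[
7\ln k\sum_{t:\,n_t>n_*}n_t^{-1/8}\ \le\ 14n_*^{-1/8}\ln k\ =\ \frac{1}{100D}.
\]
Let $S_B$ be the set of $\xi\in S$ such that $B$ fully detects $\xi-f$ for all other $f\in S$. A union bound over $j$ gives $\E|S_B|\ge0.99|S|$.

Apply Lemma~\ref{lem:spread} to $S_B$, and let $S'$ be its points of load at most $\Lambda$. Then $\E|S'|\ge0.98|S|$. Let $S_A$ be the set of $\xi\in S'$ with $\tn{A(\xi-\xi')}>4/D$ for all other $\xi'\in S'$. Given $B$ and $A_1$, a point of $S'$ is removed with probability at most $\Lambda\cdot\eps/\Lambda\le0.01$. Thus $\E|S_A|\ge0.97|S|$.

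Finally, fix $B$, $A_1$ and a frequency $f$. The points $\xi\in S'$ with $\tn{A_1(f-\xi)}\le2/D$ have images within $4/D$ of each other, so there are at most $\Lambda$ of them. Each one with $|f-\xi|\ge\eta_0$ also collides with $f$ under $A_2$ with probability at most $\eps/\Lambda$. Integrating over $f$ with respect to $\nu$ gives the last claim.
\end{proof}

\section{Filter and \HashToBins}\label{sec:bins}

\subsection{The filter and the sample points}
Let $R:=rD$, and let $Q$ be the power of two in $[8mR,16mR)$. The \emph{grid} is $Q^{-1}\Z^m/\Z^m$, and $[\theta]$ denotes a grid point nearest to $\theta$. Since $m=O(r)$, our choice of $C_1$ ensures $33mr^2\le D^\alpha$.

Let $w$ be the distribution on $\Z^m\cap[-R,R]^m$ whose coordinates are independent sums of $r$ uniform elements of $\{-D,\dots,D\}$. Then
\[
\wh w(\theta):=\E_{t\sim w}e(\theta^\top t)=\prod_{i\le m}\left(\frac{\sin(\pi(2D+1)\theta_i)}{(2D+1)\sin(\pi\theta_i)}\right)^{r}.
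\]

\begin{definition}[Sample points]
The set of \emph{probes} is $\cP:=\{0\}\cup\{\pm2^{-j-1}T\mathbf{e}_i:\ 1\le i\le d,\ 0\le j\le J\}$. It has $L$ elements. We sample $x$ at all points $a+A^\top t$ with $a\in\cP$, $A\in\cH$ and $t$ in the support of $w$. The distribution $\mu$ is the law of this point when $a$ and $A$ are uniform and $t\sim w$.
\end{definition}

By Theorem~\ref{thm:hash} and the duration requirement, $|A^\top t|\le T/(8L)$. So all samples lie in $[-T,T]^d$.

\begin{fact}[Filter]\label{fact:filter}
We have $0\le\wh w\le1$, and:
\begin{description}
\item[Part (a):] $\wh w(\theta)\le2^{-r}$ if $\tn\theta\ge1/D$.
\item[Part (b):] $\wh w(\theta-[\theta])\ge1/2$.
\item[Part (c):] $1-\wh w(A\Delta)\le T\|\Delta\|_1/L$ for all $A\in\cH$ and $\Delta\in\R^d$.
\end{description}
\end{fact}
\begin{proof}
Nonnegativity holds because $r$ is even. Part (a) follows from $|\sin\pi s|\ge2\tn s$. Parts (b) and (c) follow from $|e(s)-1|\le2\pi|s|$.
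\end{proof}

For a function $y$, define the \emph{bin vector} $\cF_{A,\theta}[y]\in\C^{\cP}$ by
\[
\cF_{A,\theta}[y](a):=\E_{t\sim w}\,y(a+A^\top t)\,e(-\theta^\top t).
\]
Its entries are at most $\|y\|_\infty$ in absolute value. For a tone $\tau$, write $\Phi(\tau):=(\tau(a))_{a\in\cP}$. Then
\[
\cF_{A,\theta}[\tau]=\wh w(Af_\tau-\theta)\,\Phi(\tau).
\]

We compute bin vectors with the Taylor form of the nonuniform FFT \cite{ad96}.

\begin{fact}[Nonuniform FFT]\label{fact:nufft}
Given points $\theta_1,\dots,\theta_P$, consider the matrix $(e(\theta_p^\top t))_{p,t}$, where $t\in\Z^m\cap[-R,R]^m$. It agrees entrywise, to within $2^{-r}$, with a matrix that can be applied, and whose transpose can be applied, in time $O(mr^m(Q^m\log Q+P))$.
\end{fact}
\begin{proof}
Write $e(\theta^\top t)=e([\theta]^\top t)\prod_ie((\theta_i-[\theta]_i)t_i)$. Expand each factor of the product to $r$ Taylor terms. The arguments of these exponentials are at most $\pi R/Q\le1/(2m)$ in absolute value, so the total error is at most $2^{-r}$. Each of the $r^m$ resulting monomials costs one FFT on the grid.
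\end{proof}

\subsection{\HashToBins: algorithm}
An \emph{estimate} $z$ is a sum of at most $k$ tones with $2\sigma$-separated frequencies in $[-F,F]^d$. Consider a partial matching between the tones of $x^*$ and those of $z$. Its \emph{cost} has a term $\|x_i-\tau\|_\infty$ for each matched pair, and a term equal to the absolute amplitude for each unmatched tone. Let $\err(z)$ be the least cost.

Two tones whose frequencies are at least $\sigma/4$ apart satisfy $\|x_i-\tau\|_\infty=|v_i|+|v_\tau|$, because $T\sigma\ge2$. So the least cost is attained by matching exactly the pairs at distance less than $\sigma/4$. This writes $x^*-z$ as a sum of \emph{atoms}, each of the form $x_i-\tau$, $x_i$ or $-\tau$. The norms of the atoms sum to $\err(z)$. Put
\[
V:=\|v\|_1+\err(z)+\|\wh h\| .
\]
The absolute amplitudes of $z$ sum to at most $V$.

The procedure \HashToBins{} takes $z$, a matrix $A$, a point $\theta$, and a tone $\tau$ that is zero or belongs to $z$. It returns a vector $Y_A(\theta,\tau)\in\C^\cP$ as follows.
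\begin{enumerate}
\item Evaluate $z$ at the sample points of $A$, and then evaluate $\cF_{A,\theta}[x-z]$. Both steps use Fact~\ref{fact:nufft}, with all requested points $\theta$ in one batch.
\item If $\tau\ne0$ and $\tn{Af_\tau-\theta}\le1/D$, add $\cF_{A,\theta}[\tau]$.
\end{enumerate}
Let $G_{A,a}^2:=\E_{t\sim w}|g(a+A^\top t)|^2$. The approximations in step 1 change entry $a$ by at most $2^{-r}(G_{A,a}+O(V))$.

To choose $\tau$, we store the frequencies of $z$ in the grids of Fact~\ref{fact:grid} with side $\sigma/4$. The procedure $\Lookup(\xi)$ returns the tone of $z$ that shares a cell with $\xi$, or zero if there is none. A returned tone is at distance less than $\sigma/4$ from $\xi$. A tone at distance less than $\eta_0$ is always returned.

\subsection{\HashToBins: error}
Fix $\xi\in[-F,F]^d$. An atom is \emph{local} to $\xi$ if one of its frequencies is at distance less than $\sigma/4$ from $\xi$. All frequencies of local atoms are at distance less than $\sigma/2$ from $\xi$. So the local atoms sum to $x_\xi-\tau_\xi$, where $x_\xi$ is one true tone or zero, and $\tau_\xi$ is one tone of $z$ or zero. Either $\Lookup(\xi)=\tau_\xi$, or $\Lookup(\xi)=0$ and the frequency of $\tau_\xi$ is at least $\eta_0$ away from $\xi$. In the second case we say that $\tau_\xi$ is \emph{missed}.

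\begin{definition}[Error at a frequency]
Let
\[
\Err(\xi,A):=\max_{\theta\in\{A\xi,[A\xi]\}}\big\|Y_A(\theta,\Lookup(\xi))-\cF_{A,\theta}[x_\xi]\big\|_1 .
\]
Let $\cE(\xi)$ be the least number such that $\Err(\xi,A)\le\cE(\xi)$ for at least $2/3$ of the matrices in $\cH$. We call these matrices \emph{good for $\xi$}.
\end{definition}

\begin{lemma}[Performance guarantee for \HashToBins]\label{lem:weak}
Let $S\subset[-F,F]^d$ be $2\eta_0$-separated, with $|S|\le k$. Let $\loc(\xi)$ be the mass of $|\wh h|$ at distance less than $\eta_0$ from $\xi$. The $s$-th largest of the numbers $\cE(\xi)-L\loc(\xi)$, for $\xi\in S$, is at most
\begin{equation}\label{eq:weak}
O(L)\cdot\Big(\frac{\N}{\sqrt s}+\frac{\eps(\err(z)+\|\wh h\|)}{s}+2^{-r}V\Big).
\end{equation}
Consequently,
\[
\sum_{\xi\in S}\cE(\xi)\ \lesssim\ L\big(\sqrt k\,\N+\|\wh h\|+\eps\log k\cdot\err(z)+k2^{-r}V\big).
\]
\end{lemma}
\begin{proof}
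Keep only the $s$ points with the largest values, and let $\lambda$ be the smallest of these values. We may assume $\lambda>0$. Let $\nu$ be $|\wh h|$ plus, for each atom, a point mass at each of its frequencies equal to the norm of the atom. Then $\|\nu\|\le\|\wh h\|+2\err(z)$.

Take the sets $S_A$ of Theorem~\ref{thm:hash}. Call $(\xi,A)$ \emph{clean} if $\xi\in S_A$ and, in case $\tau_\xi$ is missed, $\tn{A(f_{\tau_\xi}-\xi)}>2/D$. By Properties I and II, at least $0.96$ of all pairs are clean. For each $\xi$, more than $1/3$ of the matrices have $\Err(\xi,A)\ge\cE(\xi)$. Therefore
\begin{equation}\label{eq:lower}
\E_A\sum_{\xi:\,(\xi,A)\text{ clean}}\big(\Err(\xi,A)-L\loc(\xi)\big)_+\ \ge\ \lambda s/4 .
\end{equation}

We now bound the left side from above. For a clean pair, let $\theta_\xi$ attain the maximum in $\Err(\xi,A)$. It lies within $1/D$ of $A\xi$. Write
\[
x-z=x_\xi-\tau_\xi+(\text{non-local atoms})+h+g .
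\]
The term $-\tau_\xi$ is either cancelled in step 2, or it contributes at most $2^{-r}V$ to each entry by Fact~\ref{fact:filter}(a).

Say that $f$ \emph{collides} with $\xi$ if $\tn{A(f-\xi)}\le2/D$. A non-local atom with a colliding frequency contributes at most its norm to each entry. The colliding part of $\wh h$ contributes at most its mass. All other non-local atoms and the rest of $\wh h$ contribute $O(2^{-r}V)$ in total, again by Fact~\ref{fact:filter}(a). Let $\nu_{\xi,A}$ be the $\nu$-measure of the colliding frequencies at distance at least $\eta_0$ from $\xi$. We obtain
\[
\Err(\xi,A)-L\loc(\xi)\ \le\ L\nu_{\xi,A}+\|\cF_{A,\theta_\xi}[g]\|_1+2^{-r}\sum_aG_{A,a}+O(L2^{-r}V).
\]

By Property II, the first terms have expected sum at most $L\eps\|\nu\|$.

For fixed $A$, the points $\theta_\xi$ of clean pairs are more than $2/D$ apart. So the functions $t\mapsto e(\theta_\xi^\top t)$ have a Gram matrix in $L^2(w)$ of norm at most $1+k2^{-r}\le2$. Hence $\sum_\xi|\cF_{A,\theta_\xi}[g](a)|^2\le2G_{A,a}^2$ for each $a$. Also $\E_A\sum_aG_{A,a}\le L\N$. By Cauchy--Schwarz, the second and third terms have expected sum $O(L\sqrt s\,\N)$.

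Comparing with \eqref{eq:lower} proves \eqref{eq:weak}. For the last claim, sum over $s$. The balls that define $\loc$ are disjoint, so $\sum_\xi\loc(\xi)\le\|\wh h\|$.
\end{proof}

\section{Locate a single tone}\label{sec:loc}

The procedure $\Decode(u)$ turns a vector $u\in\C^\cP$ into a tone by the usual phase doubling. The amplitude is $u_0$. Coordinate $i$ of the frequency is found as follows.
\begin{enumerate}
\item For $0\le j\le J$, let $s_j:=2^{-j}T$ and $a:=s_j\mathbf{e}_i/2$. Let $\varphi_j:=(\arg u_a-\arg u_{-a})/(2\pi)$.
\item Put $y_{J+1}:=0$. For $j=J,\dots,0$, let $y_j$ be a solution of $s_jy\equiv\varphi_j\pmod1$ nearest to $y_{j+1}$.
\item Return the point of $[-F,F]$ nearest to $y_0$.
\end{enumerate}
This takes $O(L)$ time.

\begin{lemma}[Guarantee of \Decode]\label{lem:decode}
Let $\tau$ be a tone, let $\kappa\ge\|u-\Phi(\tau)\|_1$, and let $\tau':=\Decode(u)$. Then $\|\tau'-\tau\|_\infty\le21\kappa$. If $|v_\tau|>10\kappa$, then also $|v_\tau|\,T\,\|f_{\tau'}-f_\tau\|_1\le\kappa/4$.
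\end{lemma}
\begin{proof}
If $|v_\tau|\le10\kappa$, then $\|\tau'-\tau\|_\infty\le|u_0|+|v_\tau|\le21\kappa$.

Otherwise, fix $i$ and let $f$ be coordinate $i$ of $f_\tau$. Since $\arcsin s\le\pi s/2$ on $[0,1]$,
\[
\tn{\varphi_j-s_jf}\ \le\ \gamma_j:=\frac{|u_a-\tau(a)|+|u_{-a}-\tau(-a)|}{4|v_\tau|}\ \le\ \frac1{40}.
\]
We have $|y_{J+1}-f|\le F\le1/(4s_J)$. Suppose $|y_{j+1}-f|\le1/(4s_j)$. Some solution of $s_jy\equiv\varphi_j$ is within $\gamma_j/s_j$ of $f$. It is at distance less than $1/(2s_j)$ from $y_{j+1}$, so it equals $y_j$. Thus $|y_j-f|\le\gamma_j/s_j\le1/(8s_j)$, and the induction continues.

At the end $|y_0-f|\le\gamma_0/T$, and step 3 does not increase this error. Different coordinates use different probes, so summing over $i$ gives the second claim. Finally,
\[
\|\tau'-\tau\|_\infty\le|u_0-v_\tau|+2\pi|v_\tau|T\|f_{\tau'}-f_\tau\|_1\le3\kappa. \qedhere
\]
\end{proof}

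\section{Sparse recovery}\label{sec:rec}

\subsection{\OneStage: algorithm}
The procedure \OneStage{} takes an estimate $z$ and returns a new estimate $z'$.
\begin{enumerate}
\item {\bf Locate.} Consider every $A\in\cH$, every grid point $b$, and every $\tau$ that is zero or is a tone of $z$ with $\tn{Af_\tau-b}\le1/D$. Put the frequency of $\Decode(Y_A(b,\tau))$ into a set $\Xi$.

\item {\bf Estimate.} For $\xi\in\Xi$ and $A\in\cH$, let $u^{\xi,A}:=Y_A(A\xi,\Lookup(\xi))$. Each pair $c=(\xi,A)$ is a \emph{candidate}, and we write $\xi_c:=\xi$. Let $\rad(c)$ be the least number such that $\|u^{\xi,A}-u^{\xi,A'}\|_1\le\rad(c)$ for at least half of the $A'\in\cH$. Put
\[
\tau_c:=\Decode(u^{\xi,A}),\qquad\score(c):=|u^{\xi,A}_0|-2\rad(c).
\]
Keep $c$ if $\score(c)\ge0$ and $|f_{\tau_c}-\xi|\le\sigma/4$.

\item {\bf Merge.} Scan the kept candidates in order of decreasing score. Select $c$ unless $f_{\tau_c}$ shares a cell with the frequency of an earlier selected tone, in one of the grids of Fact~\ref{fact:grid} with side $\eta/4$. Stop after $k$ selections. Return the sum $z'$ of the selected tones $\tau_c$.
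\end{enumerate}
By Fact~\ref{fact:grid}, the selected frequencies are $2\sigma$-separated. So $z'$ is an estimate.

\subsection{\OneStage: performance guarantees}
In this subsection $x_\xi$ and $\cE(\xi)$ refer to the input estimate $z$. We write $v_\xi$ for the amplitude of $x_\xi$.

\begin{lemma}[Soundness]\label{lem:sound}
Every candidate $c=(\xi,A)$ satisfies
\[
\score(c)\le|v_\xi|+\cE(\xi),\qquad\|\tau_c-x_\xi\|_\infty\le21\big(|v_\xi|-\score(c)+2\cE(\xi)\big).
\]
\end{lemma}
\begin{proof}
Since $1/2+2/3>1$, some $A'$ that is good for $\xi$ has $\|u^{\xi,A}-u^{\xi,A'}\|_1\le\rad(c)$. So for some $\lambda\in[0,1]$,
\[
\|u^{\xi,A}-\Phi(\lambda x_\xi)\|_1\le\rad(c)+\cE(\xi).
\]
The entry at $0$ gives $\score(c)\le\lambda|v_\xi|-\rad(c)+\cE(\xi)$. This proves the first claim. It also gives
\[
\rad(c)+(1-\lambda)|v_\xi|\le|v_\xi|-\score(c)+\cE(\xi).
\]
By Lemma~\ref{lem:decode}, $\|\tau_c-x_\xi\|_\infty\le21(\rad(c)+\cE(\xi))+(1-\lambda)|v_\xi|$. The second claim follows.
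\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
Suppose $|v_i|>20\cE(f_i)$. Then there is $\xi_i\in\Xi$ with $|\xi_i-f_i|\le1/(40T)$ such that the following holds. Put $\cE_i:=\cE(f_i)+\cE(\xi_i)$. If $|v_i|>20\cE_i$, then some kept candidate $c_i$ has
\[
\score(c_i)\ge|v_i|-5\cE_i,\qquad|f_{\tau_{c_i}}-f_i|\le1/(40T).
\]
\end{lemma}
\begin{proof}
Take $A$ good for $f_i$, and let $b:=[Af_i]$. The vector $Y_A(b,\Lookup(f_i))$ is decoded in step 1. Indeed, it equals $Y_A(b,0)$ if the tone returned by \Lookup{} hashes farther than $1/D$ from $b$. By Fact~\ref{fact:filter}(b), this vector is within $\cE(f_i)$ of $\Phi(\lambda x_i)$ in $\ell_1$-norm, for some $\lambda\ge1/2$. By Lemma~\ref{lem:decode}, its decoded frequency $\xi_i$ satisfies
\[
|v_i|\,T\,\|\xi_i-f_i\|_1\le\cE(f_i)/2 .
\]
In particular $|\xi_i-f_i|\le1/(40T)$, and so $x_{\xi_i}=x_i$.

Let $A'$ be any matrix that is good for $\xi_i$. By Fact~\ref{fact:filter}(c),
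\[
\|u^{\xi_i,A'}-\Phi(x_i)\|_1\le\cE(\xi_i)+L|v_i|\big(1-\wh w(A'(f_i-\xi_i))\big)\le\cE_i .
\]
So $c_i:=(\xi_i,A')$ has $\rad(c_i)\le2\cE_i$ and $\score(c_i)\ge|v_i|-5\cE_i$. If $|v_i|>20\cE_i$, this score is positive, and Lemma~\ref{lem:decode} bounds the error in the frequency. Since $1/(20T)\le\sigma/4$, the candidate is kept.
\end{proof}

\begin{lemma}[Guarantee of \OneStage]\label{lem:stage}
There are three $2\eta_0$-separated subsets of $[-F,F]^d$, each of size at most $k$, and a partial matching between $x^*$ and $z'$, with the following property. Each term in the cost of the matching is at most a constant times a sum of $O(1)$ values $\cE(\xi)$, with $\xi$ in these sets. Each such value is used for $O(1)$ terms.
\end{lemma}
\begin{proof}
The three sets are the true frequencies, the points $\xi_i$ of Lemma~\ref{lem:complete}, and the points $\xi_c$ of the selected candidates. The last set is $3\sigma/2$-separated. So each true tone equals $x_{\xi_c}$ for at most one selected $c$, and in that case we match the two. An unmatched selected candidate has $x_{\xi_c}=0$. By Lemma~\ref{lem:sound}, it has score at most $\cE(\xi_c)$ and cost at most $42\cE(\xi_c)$.

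For each $i$ we will find a number $e_i$ such that either $|v_i|\le e_i$, or $x_i$ is matched to a candidate of score at least $|v_i|-e_i$. An unmatched $x_i$ then costs at most $e_i$. Scores of kept candidates are nonnegative, so by Lemma~\ref{lem:sound} a matched pair $(x_i,\tau_c)$ costs at most $21(e_i+2\cE(\xi_c))$.

If $|v_i|\le20\cE(f_i)$, take $e_i=20\cE(f_i)$. Otherwise, if $|v_i|\le20\cE_i$, take $e_i=20\cE_i$. In the remaining case, consider the candidate $c_i$ of Lemma~\ref{lem:complete}.

\medskip\noindent{\bf Case (i): the scan reaches $c_i$.} Then some selected $c$, possibly $c_i$ itself, has score at least $\score(c_i)$ and frequency within $\eta/4$ of that of $c_i$. So $|f_{\tau_c}-f_i|<\eta/2$. This means that $c$ arises here for only one $i$, and that $x_{\xi_c}$ is $x_i$ or zero. If it is $x_i$, take $e_i=5\cE_i$. If it is zero, then $|v_i|-5\cE_i\le\score(c)\le\cE(\xi_c)$, and we take $e_i=5\cE_i+\cE(\xi_c)$.

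\medskip\noindent{\bf Case (ii): the scan stops earlier.} Then $k$ candidates are selected, each with score at least $\score(c_i)$. If $x_i$ is matched, take $e_i=5\cE_i$. There are at least as many unmatched selected candidates as unmatched true tones. So we can assign to each unmatched $x_i$ its own unmatched selected $c$. As before, $|v_i|\le e_i:=5\cE_i+\cE(\xi_c)$.
\end{proof}

\subsection{\RecoveryStage}
The procedure \RecoveryStage{} builds $\cH$, reads the samples and sets $z:=0$. It then repeats $z:=\OneStage(z)$ for $\lceil\log(2/\delta)\rceil+1$ rounds, and outputs the tones of $z$.

\begin{theorem}[\RecoveryStage]\label{thm:main}
Assume the setup and the duration requirement of Definition~\ref{def:setup}, so that $L=\Theta(d\log(4FT))$ and $r=\Theta(\log(kL/\delta))$. The procedure \RecoveryStage{} is deterministic, and its sample points depend only on the parameters. Its sample complexity and total running time are at most
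\[
k^{1+O(\alpha)}\cdot L^{O(1)}\cdot2^{O(\alpha^{-3}\log^2r)} .
\]
Pad the true tones and the output tones with zeros, to $k$ tones each. For every $x^*$, $h$ and $g$, the output tones $x_i'$ can be ordered so that the errors $\rho_i:=\|x_i-x_i'\|_\infty$ satisfy the following.
\begin{description}
\item[Property I:] $\big\|\sum_ix_i'-x^*\big\|_\infty\le\sum_i\rho_i\le O(L)\cdot(\sqrt k\,\N+\|\wh h\|)+\delta\|v\|_1$.
\item[Property II:] If $h=0$, there is a set $I$ of at most $k^{1-\alpha}$ indices such that
\[
\sum_{i\notin I}\rho_i^2\ \lesssim\ L^2\log k\cdot\N^2+\delta^2\|v\|_2^2 .
\]
\end{description}
\end{theorem}
\begin{proof}
{\bf Sample complexity and running time.} Recall that $33mr^2\le D^\alpha$. There are at most $|\cH|\,L\,(2R+1)^m\le|\cH|\,L\,D^{(1+\alpha)m}$ samples. For each $A$, step 1 of \OneStage{} decodes at most
\[
Q^m+k(2Q/D+1)^m\le D^{(1+\alpha)m}+kD^{\alpha m}
\]
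vectors, and $|\Xi|$ is at most $|\cH|$ times this number. By Fact~\ref{fact:nufft}, all bin vectors of a round cost $|\cH|\,r^m(Q^m+k+|\Xi|)\poly(L,D)$, and $r^m\le D^{\alpha m}$. The radii cost $O(|\Xi||\cH|^2L)$. Sorting and the grid operations, done with balanced search trees, cost $\poly(L,D)$ per candidate. There are $O(r)$ rounds. The stated bound now follows from Theorem~\ref{thm:hash}.

\medskip\noindent{\bf Property I.} By Lemmas~\ref{lem:stage} and~\ref{lem:weak}, the matching produced in a round has cost at most
\[
O(L)\cdot\big(\sqrt k\,\N+\|\wh h\|+\eps\log k\cdot\err(z)+k2^{-r}V\big).
\]
We have $L\eps\log k\le1/C_0$ and $Lk2^{-r}\le\delta/C_0$. So for large $C_0$ this cost, and hence $\err(z')$, is at most
\[
\tfrac12\err(z)+O(L)\cdot(\sqrt k\,\N+\|\wh h\|)+\tfrac\delta4\|v\|_1 .
\]
Initially $\err(z)=\|v\|_1$. After $\lceil\log(2/\delta)\rceil$ rounds, and in the round that follows, the cost is at most $O(L)\cdot(\sqrt k\,\N+\|\wh h\|)+\delta\|v\|_1$. Order the output by the matching of the last round, and pair the unmatched tones arbitrarily. The triangle inequality gives Property I.

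\medskip\noindent{\bf Property II.} Let $h=0$, and let $z$ be the input to the last round. Then
\[
\err(z)\lesssim L\sqrt k\,\N+\delta\|v\|_1,\qquad V\lesssim L\sqrt k\,\N+\|v\|_1 .
\]
Each $\rho_i$ is at most the sum of two terms of the cost. By Lemma~\ref{lem:stage}, for some constant $C$ and every $\lambda$, the number of $i$ with $\rho_i>C\lambda$ is at most $C$ times the number of points in the three sets with $\cE(\xi)>\lambda$. So the $s$-th largest $\rho_i$ obeys \eqref{eq:weak}, with a larger constant.

Let $I$ hold the $\lfloor k^{1-\alpha}\rfloor$ largest errors. Summing the squares of \eqref{eq:weak} over $s>k^{1-\alpha}$ gives
\[
\sum_{i\notin I}\rho_i^2\ \lesssim\ L^2\big(\N^2\log k+\eps^2k^{\alpha-1}\err(z)^2+k4^{-r}V^2\big).
\]
Substituting $L\eps\le k^{-\alpha}$, $L2^{-r}\le\delta/k$ and $\|v\|_1^2\le k\|v\|_2^2$ gives Property II.
\end{proof}

For fixed $\alpha$ and $\delta=1/\poly(k)$, the factor $2^{O(\alpha^{-3}\log^2r)}$ is $(kL)^{o(1)}$. The duration requirement then holds once $T\eta$ exceeds a polynomial in $d$, $\log k$ and $\log(F/\eta)$. Dividing $\alpha$ by an absolute constant gives the informal theorems of the introduction.

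\section{Conclusion and future directions}\label{sec:con}

We have shown that super-resolution in almost linear time needs neither randomness nor a cost exponential in the dimension. Several questions remain.

\medskip\noindent{\bf Sum-of-squares error.} Property II leaves out $k^{1-\alpha}$ tones. Can a deterministic algorithm cover all tones in almost linear time?

\medskip\noindent{\bf Approximation ratio.} The factor $L$ arises because noise can concentrate on a single probe. A probe set that corrects errors might reduce it to a constant.

\medskip\noindent{\bf Duration and running time.} It is open whether a deterministic algorithm can reach the logarithmic duration of \cite{ps15,jls23} at almost linear cost. It is also open whether $k^{1+\alpha}$ can be replaced by $k\poly(\log k)$.

\begin{thebibliography}{BKM+23}
\small
\bibitem[AD96]{ad96} C. Anderson and M. D. Dahleh. Rapid computation of the discrete Fourier transform. \emph{SIAM J. Sci. Comput.}, 1996.
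\bibitem[BIR08]{bir08} R. Berinde, P. Indyk and M. Ru\v{z}i\'c. Practical near-optimal sparse recovery in the L1 norm. \emph{Allerton}, 2008.
\bibitem[BKM+23]{bkm23} K. Bringmann, M. Kapralov, M. Makarov, V. Nakos, A. Yagudin and A. Zandieh. Traversing the FFT computation tree for dimension-independent sparse Fourier transforms. \emph{SODA}, 2023.
\bibitem[CF14]{cf14} E. Cand\`es and C. Fernandez-Granda. Towards a mathematical theory of super-resolution. \emph{Comm. Pure Appl. Math.}, 2014.
\bibitem[Cha98]{c98} T. M. Chan. Approximate nearest neighbor queries revisited. \emph{Discrete Comput. Geom.}, 1998.
\bibitem[CI17]{ci17} M. Cheraghchi and P. Indyk. Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform. \emph{ACM Trans. Algorithms}, 2017.
\bibitem[CKPS16]{ckps16} X. Chen, D. Kane, E. Price and Z. Song. Fourier-sparse interpolation without a frequency gap. \emph{FOCS}, 2016.
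\bibitem[CL26]{cl26} M. Cheraghchi and J. Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334, 2026.
\bibitem[CM21]{cm21} S. Chen and A. Moitra. Algorithmic foundations for the diffraction limit. \emph{STOC}, 2021.
\bibitem[HIKP12]{hikp12} H. Hassanieh, P. Indyk, D. Katabi and E. Price. Nearly optimal sparse Fourier transform. \emph{STOC}, 2012.
\bibitem[HK15]{hk15} Q. Huang and S. Kakade. Super-resolution off the grid. \emph{NIPS}, 2015.
\bibitem[HLW06]{hlw06} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.
\bibitem[Iwe13]{i13} M. Iwen. Improved approximation guarantees for sublinear-time Fourier algorithms. \emph{Appl. Comput. Harmon. Anal.}, 2013.
\bibitem[JLS23]{jls23} Y. Jin, D. Liu and Z. Song. Super-resolution and robust sparse continuous Fourier transform in any constant dimension: nearly linear time and sample complexity. \emph{SODA}, 2023. arXiv:2005.06156.
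\bibitem[KKLZ26]{kklz26} A. Kalavasis, P. K. Kothari, S. Li and M. Zampetakis. Learning mixture models via efficient high-dimensional sparse Fourier transforms. arXiv:2601.05157, 2026.
\bibitem[LN20]{ln20} Y. Li and V. Nakos. Deterministic sparse Fourier transform with an $\ell_\infty$ guarantee. \emph{ICALP}, 2020.
\bibitem[Moi15]{m15} A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. \emph{STOC}, 2015.
\bibitem[MZIC19]{mzic19} S. Merhi, R. Zhang, M. Iwen and A. Christlieb. A new class of fully discrete sparse Fourier transforms: faster stable implementations with guarantees. \emph{J. Fourier Anal. Appl.}, 2019.
\bibitem[NW94]{nw94} N. Nisan and A. Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 1994.
\bibitem[PS15]{ps15} E. Price and Z. Song. A robust sparse Fourier transform in the continuous setting. \emph{FOCS}, 2015.
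\bibitem[RRV02]{rrv02} R. Raz, O. Reingold and S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. Syst. Sci.}, 2002.
\bibitem[RV05]{rv05} E. Rozenman and S. Vadhan. Derandomized squaring of graphs. \emph{RANDOM}, 2005.
\bibitem[Tre01]{t01} L. Trevisan. Extractors and pseudorandom generators. \emph{J. ACM}, 2001.
\bibitem[TUZ07]{tuz07} A. Ta-Shma, C. Umans and D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica}, 2007.
\end{thebibliography}

\end{document}
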